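# Minimum-Cost Matching in Non-Bipartite Minor-Free Graphs in $n^{4/3+o(1)}$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $h$, we compute a minimum-cost maximum-cardinality matching of a $K_h$-minor-free graph in $n^{4/3+o(1)}\log(nC)$ expected time, where costs are integers of magnitude at most $C$. The graph need not be bipartite. This lowers the exponent $7/5$ of Lahn and Raghvendra and removes their bipartiteness assumption. Their bipartite problem has since been solved in near-linear time by flow methods. Without bipartiteness, the best published exponent has been $3/2$ since 1980, even for planar graphs.

We lengthen the edges at a small separator and flatten the inherited blossoms. A nearly shortest augmenting path then usually consists of two paths in a directed network and a middle part inside one small piece. We sample middles locally and route the ends of many of them with one minimum-cost flow.

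## 1 Introduction

Let $G=(V,E)$ have $n$ vertices and integer edge costs $c(e)$ with $|c(e)|\le C$. A matching is *optimal* if it has the most edges and, subject to that, the least total cost. We study how fast one can be found in graphs with small separators.

Call a class of graphs *separable* if it is closed under subgraphs and each $k$-vertex member has two properties:

- It has $O(k)$ edges.
- In $k^{1+o(1)}$ time, one can find $O(\sqrt k)$ vertices whose removal leaves components of at most $2k/3$ vertices.

For fixed $h$, the $K_h$-minor-free graphs are separable [2].

**Previous work.** Lipton and Tarjan [14] solved weighted matching in planar graphs in $O(n^{3/2}\log n)$ time. For graphs with $m$ edges, Gabow and Tarjan [8] gave a scaling algorithm, which Duan, Pettie and Su [5] improved to $O(m\sqrt n\log(nC))$ time. Both approaches have exponent $3/2$ on minor-free graphs.

Lahn and Raghvendra [11] reached $\tilde O(n^{7/5}\log(nC))$ for bipartite minor-free graphs. Bipartite matching is a flow problem, and flows can now be computed in near-linear time, on separable graphs [4] and in general [3, 18]. There has also been recent progress on unweighted non-bipartite matching [13, 15], including an almost-linear algorithm [15]. For weighted non-bipartite planar graphs, we know of no published bound of the form $n^{3/2-\varepsilon}\operatorname{polylog}C$.

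| Method | Bipartite, minor-free | Non-bipartite, minor-free |
|---|---|---|
| Separators | $\tilde O(n^{3/2})$ [2, 14] | $\tilde O(n^{3/2})$ [2, 14] |
| Scaling | $\tilde O(n^{7/5}\log(nC))$ [11] | $O(n^{3/2}\log(nC))$ [5] |
| Flows | $n\operatorname{polylog}(nC)$ [4, 18] | – |
| This paper | $n^{4/3+o(1)}\log(nC)$ | $n^{4/3+o(1)}\log(nC)$ |

### 1.1 Our results

**Theorem 1.1.** *For every separable class, a Las Vegas algorithm computes an optimal matching in $n^{4/3+o(1)}\log(nC)$ expected time. In particular, this holds for $K_h$-minor-free graphs with fixed $h$.*

Weighted planar maximum cut reduces to planar weighted matching on $O(n)$ vertices [16], so it has the same bound. We do not reach near-linear time, and flow algorithms remain faster on bipartite inputs.

### 1.2 Our approach

Lahn and Raghvendra add an error at the separator and replace each piece by its boundary-to-boundary distances. Such distances do not suffice in a non-bipartite graph, because two segments may use one matched edge in opposite directions.

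We also lengthen the edges at the separator, but for a different purpose. Consider Edmonds' search shortly before it finds an augmenting path. The part it explored long ago behaves like a directed flow network. The added lengths confine the remainder of a nearly shortest path to one piece.

This picture fails when deep blossoms from earlier searches open up in the explored part. We therefore work in a *model* in which slacks are multiplied by $Q=n^{1/6+o(1)}$, so that inherited blossoms are relatively shallow. The distortion costs a factor $Q$ in the number of phases.

The treatment of small and large blossoms between scales is due to Duan, Pettie and Su [5]. Doubling prices along used paths follows Garg and Könemann [9]. Sampling candidates until few survive is in the spirit of filtering [12] and adaptive sequencing [1].

### 1.3 Overview of the algorithm

There are $O(\log(nC))$ scales. Each leaves at most $n^{1/3}$ vertices free, and these are matched at the very end.

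A scale has $O(Q\log n)$ *phases*. A phase either matches a $1/Q$ fraction of the free vertices or raises their duals. It sweeps through $O(Q)$ time *windows* of Edmonds' search in the model. Each window takes $n^{1+o(1)}$ time, plus a few searches inside one piece for each augmentation.

**Organization.** Sections 2 and 3 give background and basic operations. Section 4 shows how to find many nearly shortest paths. Section 5 reduces the theorem to one scale, which Section 6 describes and Section 7 analyzes.

## 2 Background

We write $x(A)$ for the sum of a function $x$ over a set $A$. Arithmetic on $O(\log(nC))$-bit numbers takes unit time, and $n$ is sufficiently large.

**Dual solutions.** A *blossom* is either a single vertex (a trivial blossom) or the union of an odd number, at least three, of disjoint blossoms joined in a cycle by *structure edges*. A *dual solution* consists of numbers $y(v)$, a nested family of blossoms, and a number $z_B\ge0$ for each nontrivial blossom $B$. The *slack*
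$$s(uv)=c(uv)-y(u)-y(v)+2\sum_{B\ni u,v}z_B$$
must be nonnegative on all edges and zero on structure edges. The *depth* of $B$ is $\sum_{B'\supseteq B}z_{B'}$. For a matching $N$, put
$$\operatorname{ex}_B(N)=|B|-1-2|N\cap E[B]|,\qquad \operatorname{gap}(N)=s(N)+\sum_Bz_B\operatorname{ex}_B(N).$$
The *excess* $\operatorname{ex}_B(N)$ is even and nonnegative. Exactly $\operatorname{ex}_B(N)+1$ vertices of $B$ are not matched inside $B$. With $\operatorname{val}=y(V)-\sum_Bz_B(|B|-1)$, summing slacks gives
$$c(N)+\sum_{v\text{ free in }N}y(v)=\operatorname{val}+\operatorname{gap}(N).\tag{1}$$

For each $v\in B$, the structure edges contain a *standard* perfect matching of $B-v$, with excess zero on all sub-blossoms. To *normalize* $N$, make it standard inside each blossom that is maximal among those of excess zero. This keeps the covered vertices and does not increase the cost. Afterwards, every ancestor of a blossom with positive excess has positive excess.

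A *state* is a dual solution together with a matching $M$ of slack zero that is standard in every blossom. The *base* of a blossom is its one vertex not matched inside it. The *net-cost* of an augmenting path is $\phi(P)=\operatorname{gap}(M\oplus P)$, and the *distance* of the state is the least net-cost.

An *extension* of $M$ is a matching that covers every vertex covered by $M$. Define
$$\Psi(t)=\max_{N\text{ an extension}}\bigl(2t(|N|-|M|)-\operatorname{gap}(N)\bigr).$$

**Edmonds' search** [5, 6, 7]**.** The search starts from a state and runs in continuous time, up to half the distance. It takes $O(m\log n)$ steps. At every time it holds a state with the same matching and costs, with these properties:

- Each maximal blossom is outer, inner or unlabeled. Those containing free vertices are outer. The other outer blossoms are matched bijectively to the inner ones.
- The values $y$ and $z$ of maximal blossoms rise at unit rate if outer, fall at unit rate if inner, and are otherwise constant. Hence $\operatorname{val}$ rises at a rate equal to the number of free vertices.
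- New blossoms are outer, only inner blossoms dissolve, and outer vertices stay outer.

Augmenting whenever possible and continuing until time $t$ gives an extension attaining $\Psi(t)$.

If the state is integral and all slacks are even, the usual parity argument makes all event times integers. So before any search on $G$ whose final state we keep, we add 1 to the cost of each edge of odd slack.

**Other tools.** We use the following known results.

**(T1)** In a separable class, recursive separation finds $O(n/\sqrt r)$ vertices whose removal leaves components of at most $r$ vertices, in $n^{1+o(1)}$ time [14].

**(T2)** A minimum-cost flow with polynomially bounded integer data, and optimal potentials, can be computed in $m^{1+o(1)}$ expected time [3, 18].

**(T3)** Given a root in a digraph with nonnegative lengths, the least total length of two arc-disjoint paths to $v$ can be computed for all $v$ in $O(m\log n)$ time [17].

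**(T4)** For a $k$-vertex member of a separable class with even costs, an integral state with $y\le0$, and with $y=0$ at free vertices, can be computed in $k^{3/2+o(1)}$ time. By (1), its matching is cheapest among all matchings.

Result (T4) is the method of [14]. Recurse on the components left by a separator, then insert the separator vertices one at a time. Each starts a search rooted at it alone. The search stops when it augments, or when an outer vertex reaches $y=0$, in which case that vertex is made free.

## 3 Preliminaries

We need three operations that change costs while keeping a state.

**Charge$(v,a)$** repeats the following step until the amounts $\eta$ add up to $a$. Let $X$ be the maximal blossom containing $v$. Let $\eta$ be the remaining amount, capped at $z_X$ if $X$ is nontrivial. Subtract $\eta$ from $y$ on $X$, from $z_X$, and from the cost of the matched edge leaving $X$, if there is one. Dissolve $X$ if $z_X=0$.

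**Toll$(v,a)$** chooses $X$ and $\eta$ in the same way. If $X$ is nontrivial, it first *inflates* $X$: it adds $\eta$ to $z_X$ and subtracts $2\eta$ from the cost of every edge inside $X$. It then performs the step of Charge with $2\eta$ in place of $\eta$.

Inflation changes no slack. It adds $\eta\operatorname{ex}_X(N)$, plus a constant, to the cost of every matching $N$.

Every step finishes a call or dissolves a blossom. A batch of calls therefore takes near-linear time, with slacks updated at the end by summing along the blossom forest.

**Lemma 3.1.** *Suppose each vertex $v$ is processed with total amount $p(v)$.*

1. *Under Charge, no net-cost decreases, and afterwards $\phi(P)\ge p(V(P))$ for every augmenting path $P$. The total net-cost of vertex-disjoint augmenting paths grows by at most $p(V)$. The value $\operatorname{val}$ and the sum of the costs each fall by at most $p(V)$.*
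2. *Under Toll, each $\phi(P)$ grows by at least $p(V(P))$.*

*Proof.* A step of Charge adds $\eta$ to the slack of the unmatched edges leaving $X$ and changes no other slack. It lowers $\operatorname{val}$ by $\eta$.

An augmenting path $P$ meeting $X$ has $k\ge1$ such edges. The excess $\operatorname{ex}_X(M\oplus P)$ is $k-1$ if $P$ contains the base of $X$, and $k$ otherwise. So the step adds at least $\eta$ to the slack of $P$. It adds $\eta$ to $\phi(P)$ if $P$ contains the base, and zero otherwise.

A step of Toll adds $2\eta k-\eta\operatorname{ex}_X(M\oplus P)\ge\eta$ to $\phi(P)$. ∎

**Switch$(N)$** normalizes an extension $N$. It dissolves every blossom $B$ of positive excess, subtracting $z_B$ from $y$ on $B$. It then lowers the cost of each edge of $N$ by its slack.

**Lemma 3.2.** *Switch produces a state with matching $N$ and lowers no slack outside $N$. Costs fall by at most $\frac32\operatorname{gap}(N)$ in total, and $\operatorname{val}$ falls by at most $\frac12\operatorname{gap}(N)$.*

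*Proof.* Dissolve from the top down. Dissolving $B$ lowers $\operatorname{val}$ by $z_B$ and adds $z_B$ to the slack of the edges leaving $B$. At most $\operatorname{ex}_B(N)+1\le\frac32\operatorname{ex}_B(N)$ of these edges belong to $N$. In the surviving blossoms, $N$ is standard. ∎

**Lemma 3.3.** *Given a dual solution and a matching $N$, one can compute in near-linear time prices $p\ge0$ with $p(V)\le\frac32\operatorname{gap}(N)$ such that every matching $N'$ satisfies*
$$\operatorname{gap}(N')\ge\operatorname{gap}(N)-p(V(N\oplus N')).$$

*Proof.* Put the slack of each edge of $N$ on one endpoint. For each $B$ of positive excess, put $z_B$ on every vertex of $B$ not matched inside $B$. A vertex outside $V(N\oplus N')$ has the same mate, or none, in both matchings, so its contributions persist. ∎

**Lemma 3.4.** *If each vertex lies on at most $L$ of the augmenting paths $P_1,\dots,P_j$, then $\Psi(t)\ge\frac1{2L}\sum_i(2t-\phi(P_i))$.*

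*Proof.* Let $x=\chi^M+\frac1{2L}\sum_i(\chi^{M\oplus P_i}-\chi^M)$. This vector is nonnegative and satisfies the degree constraints, with equality on $V(M)$.

Take an odd set with $k$ vertices not matched inside it by $M$. If $k=1$, no $P_i$ increases the number of matching edges inside the set. If $k\ge3$, the increase due to $P_i$ is at most half the number of these $k$ vertices on $P_i$. So $x$ exceeds $\chi^M$ inside the set by at most $k/4\le(k-1)/2$.

By Edmonds' polytope theorem [6], $x$ is a convex combination of extensions. The objective defining $\Psi$ is affine by (1), which proves the lemma. ∎

## 4 Compressed Residual Graph

Fix $D,\Lambda,r$. A state on a graph of size $O(n)$ is *shallow* if the following hold.

- Every blossom has depth at most $D$, and every free vertex has degree one.
- There is a set $S$ of matched vertices, none in a nontrivial blossom, such that every unmatched edge at $S$ has slack at least $\Lambda$.
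- Deleting the unmatched edges at $S$ leaves components with $O(r)$ edges. We call these components *pieces*.

**Proposition 4.1.** *There is an integer $\kappa=\Theta(\log^4n)$ with the following property. Take a shallow state of distance at least $2d$, and let $D\le\delta$ and $600\delta\le\Lambda\le d$. A procedure FastMatch$(d,\delta)$ returns an extension $N$ with some number $k$ of additional edges and*
$$\operatorname{gap}(N)\le(2d+\kappa\delta)k.$$
*With high probability, $\kappa\delta k\ge\Psi(d+\delta)$. The expected time is $n^{1+o(1)}+\tilde O(kr)$.*

### 4.1 Construction

Shifting costs, assume $y=0$ initially. Then all costs are at least $-2D$, and matched edges have cost at most zero. For any alternating path $R$, put $\phi(R)=c(R\setminus M)-c(R\cap M)$. By (1), this is nonnegative if both end edges are matched. Hence $\phi(R)\ge-2D$ whenever $R$ ends with a matched edge.

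Choose $\theta\in[d-10\delta,d]$ and then $\theta'\in[\theta-250\delta,\theta-30\delta]$ uniformly at random; a fine grid suffices. Run the search until time $\theta$. From now on, duals, slacks and blossoms refer to that time, and outer or inner blossoms are maximal ones.

Put $\lambda(v)=\theta-y(v)$. Free vertices have $\lambda=0$ and non-outer vertices have $\lambda\ge\theta$. By (1),
$$\phi(R)\ge\lambda(v)\quad\text{for every even alternating path $R$ from a free vertex to $v$.}\tag{2}$$

Form a digraph on the outer blossoms. An unmatched edge from $X$ to the inner blossom matched to $X'\ne X$ gives an arc $X\to X'$, whose length is the slack of the edge. Define
$$\tau(X)=\min\{\operatorname{dist}(X,X')+\lambda(v):X'\text{ outer},\ v\in X'\}.$$
Along an arc, $\tau$ falls by at most the length of the arc.

A shortest path from $X$ to $X'$ lifts, through standard matchings, to an even alternating path $R$ from the base $b$ of $X$ to $v\in X'$. By (1), $\phi(R)=\operatorname{dist}(X,X')+\lambda(v)-\lambda(b)$. Since $\phi(R)\ge-2D$, we obtain
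$$\tau(X)\ge\lambda(b)-2D.\tag{3}$$

Call $X$, and the inner blossom matched to it, *early* if $\tau(X)\le\theta'$. All other maximal blossoms are *late*. Free vertices are early, and every late vertex has $\lambda>\theta'$.

The *compressed graph* has two parts.

- The **core** $H$ consists of the late vertices, with the late outer blossoms contracted. Assign each late maximal blossom to the piece containing its base. Keep an edge of a piece if the blossoms at both ends are assigned to that piece. The core inherits a state with no free vertices, and its components have $O(r)$ edges.
- The **network** consists of the early outer blossoms and the arcs between them. Its sources are the free vertices. Each edge from an early outer blossom to a core vertex gives an arc to that vertex, with its slack as length.

An edge joining two early outer blossoms is handled by subdivision. Add a new matched edge to the core, with one arc from each blossom to its own end. The two arc lengths sum to the slack of the original edge.

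A *solution of size $k$* consists of a matching $N$ of $H$ with $2k$ free vertices, and vertex-disjoint network paths from sources to those vertices. Its cost is their total length plus $\operatorname{gap}(N)$. Through standard matchings, it lifts to an extension with $k$ more edges whose gap at time $\theta$ equals this cost. A *connection* is a solution of size one in which $N$ differs from the matching of $H$ along a single path.

**Lemma 4.2.** *An augmenting path $P$ with $\phi(P)\le2d+2\delta$ corresponds, with probability at least $4/5$, to a connection of cost at most $22\delta$. Vertex-disjoint paths give vertex-disjoint connections.*

*Proof.* The gap of $M\oplus P$ is at most $2\delta$ at time $d$, and at most $22\delta$ at time $\theta$.

The value $z$ of an outer blossom rises at unit rate and never falls afterwards. So the times at which $M\oplus P$ has positive excess on some outer blossom have measure at most $\delta$. Thus $\theta$ avoids them with probability at least $9/10$.

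The arcs given by edges of $P$ have total length at most $22\delta$. So with probability at least $9/10$ over $\theta'$, none of them goes from a late blossom to an early one. Assume both events. Every outer blossom met by $P$, other than its two ends, is then crossed exactly twice: by the matched edge at its base and by one unmatched edge.

Let $X$ be such a blossom that is early, with base $b$ matched to $a$. By (3),
$$y(a)=c(ab)-y(b)\le\lambda(b)-\theta\le-28\delta.$$
A vertex in a nontrivial inner blossom has $y\ge-D$, because its dual fell only together with the values $z$ of initial blossoms containing it. So $a$ is a trivial blossom.

An edge from $a$ to a non-outer vertex has slack at least $28\delta-2D>22\delta$. The unmatched edge of $P$ at $a$ therefore comes from an outer blossom. That blossom is not $X$, since $P$ contains no cycle, and it is early by the second event.

Repeating this argument, we follow network arcs backwards along $P$ until we reach an end of $P$. Hence the early vertices of $P$ form an initial segment and a final segment, and both are network paths.

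If no vertex lies between these segments, one subdivided edge joins them. Otherwise, let $uv$ be an unmatched edge of the late middle part. Applying (2) from both ends of $P$ gives
$$c(uv)\le\phi(P)-\lambda(u)-\lambda(v)\le2d+2\delta-2\theta'\le522\delta<\Lambda.$$
An unmatched edge at $S$ has cost at least $\Lambda$, so the middle lies in one piece.

The middle contains the base of each outer blossom it meets. Non-outer blossoms belong to the initial state and so lie inside pieces. Thus the middle is a path of the core, and the connection costs at most the gap at time $\theta$. Each contracted blossom is used through its base, which gives disjointness. ∎

### 4.2 Finding many connections

**Lemma 4.3.** *Suppose there are $g$ vertex-disjoint connections, each of cost at most $\sigma$. In $n^{1+o(1)}+\tilde O(kr)$ expected time we can find a solution of some size $k$ and cost $O(k\sigma\log n)$. With high probability, $k=\Omega(g/\log^4n)$.*

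Let $n'=O(n)$ be the size of the compressed graph. Delete arcs longer than $\sigma$, round the other lengths up to multiples of $\sigma/n'$, and double $\sigma$. The hypothesis still holds, and (T2) now applies.

For a set $A$ of core vertices, let $F(A)$ be the maximum of $30\sigma|I|$ minus the total length of vertex-disjoint network paths from sources to $I$, over all $I\subseteq A$. This is a minimum-cost circulation problem. Split vertices to give them capacity one, and add a root $o$ with arcs to the sources and arcs of cost $-30\sigma$ from $A$.

The function $F$ is monotone and submodular. For submodularity, let $A\subseteq A'$ and $x\notin A'$. Decompose the difference of optimal flows for $A'+x$ and $A$ into simple cycles. Transfer the cycle through the arc $xo$, if any, from the first flow to the second. This gives feasible flows for $A'$ and $A+x$ with the same total value.

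Attach a free leaf to each core vertex by an edge of slack zero. Our algorithm enlarges a set $A$ and applies Charge to core vertices. For a pair $e$ of core vertices, define
$$\nu(e)=60\sigma-F(A\cup e)+F(A),\qquad \pi(e)=\nu(e)+\phi(e).$$
Here $\phi(e)$ is the least current net-cost of an augmenting path between the two leaves. Both terms can only increase. Fix $J=\Theta(\log^3n)$ with a large constant.

**Lemma 4.4.** *Given $\sigma'\le3\sigma$, in $n^{1+o(1)}$ expected time we can implicitly define a set $\mathcal L$ of* live *pairs with*
$$\{\pi\le\sigma'-\sigma/J\}\subseteq\mathcal L\subseteq\{\pi\le\sigma'\}.$$
*In $\tilde O(r)$ further time we can draw a pair as follows: choose a uniform component of $H$ containing a live pair, then a uniform vertex in it that has a live partner, then a uniform partner.*

*Proof.* Consider the residual graph of an optimal flow for $F(A)$. Let $\ell(x)$ be the distance from $o$ to $x$. Let $\ell(x,x')$ be the least total length of arc-disjoint paths from $o$ to $x$ and to $x'$.

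One new vertex adds at most $30\sigma$ to $F$. Hence $\ell(x)\ge0$ for core vertices $x\notin A$. For the same reason, $\nu(\{x,x'\})\le3\sigma$ holds exactly when $x,x'\notin A$ and $\ell(x,x')\le3\sigma$. In that case $\nu(\{x,x'\})=\ell(x,x')$.

Reduce lengths by $\ell$, so that a shortest-path tree $\mathcal T$ has length zero. By (T3), compute the least reduced length $\gamma(v)$ of two arc-disjoint paths to each $v$, with $\gamma(o)=0$. We claim that
$$\ell(x,x')=\ell(x)+\ell(x')+\min_{v\in\mathcal T[x,x']}\gamma(v).\tag{4}$$

Fix a set of arcs containing $\mathcal T$. Say that an arc *guards* $v$ if every path from $o$ to $v$ in this set uses it. By Menger's theorem, it suffices to show that one arc guards both $x$ and $x'$ exactly when every vertex of $\mathcal T[x,x']$ is guarded.

An arc guarding both lies above their common ancestor. It guards every $v\in\mathcal T[x,x']$, since a path to $v$ extends along $\mathcal T$ to $x$ or $x'$.

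Conversely, take arc-disjoint paths to $x$ and $x'$, and stop them at their first vertices $v,v'$ on $\mathcal T[x,x']$. Suppose arcs $a,a'$ guard $v,v'$. These arcs are distinct tree arcs above the common ancestor; say $a$ is the higher. Following the second path through $a'$, and then the tree, reaches $v$ without $a$. This contradiction proves (4).

Define $\mathcal L$ by rounding the last term of (4) up to a multiple of $\sigma/J$ and requiring the resulting value of $\pi$ to be at most $\sigma'$. For each of the $O(J)$ relevant multiples, the pairs whose last term exceeds it are the pairs within one class of a partition. The classes are the components of the forest where $\gamma$ exceeds that multiple, together with singletons. Number the classes.

We can now test whether a live pair joins two given subsets of a component of $H$. Try each multiple, each bit of the class number, and each value of that bit. Keep the leaves of the first subset with that value and the leaves of the second subset with the opposite value, omitting $A$. Add $\ell(x)$ to the slack of the leaf edge at $x$, merge each group into one free vertex, and run one search. The whole test takes $\tilde O(r)$ time.

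This test identifies the components containing live pairs. Binary search over prefixes of a random order then finds a uniform vertex with a partner. A second random order gives a uniform partner. ∎

*Proof of Lemma 4.3.* We run *trials* with $j=1,2,4,\dots$ until one fails, and return the last successful solution, or the empty one. A trial starts with $A=\emptyset$ and charges each core vertex $\sigma/n'$. Let $p(v)$ denote the total charged at $v$, and put $L=\lceil\log_2(3n')\rceil+1$.

Round $i=0,\dots,J-1$ proceeds as follows.

1. Compute $\mathcal L_i$ with $\sigma'=(3-i/J)\sigma$. If it is empty, the trial fails. Otherwise, draw $j$ independent pairs.
2. Add the pairs to $A$ in turn. If $\phi(e)\le3\sigma$, *accept* $e$ and double $p$ along a cheapest path for $e$, using Charge.
3. Let $A'$ be the union of the pairs accepted in this round. Compute a set $I$ and paths attaining $F(A')$.
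4. In the uncharged core, with leaves only at $I$, compute an extension attaining $\Psi(2\sigma)$. If it makes $k\ge j/(11L)$ augmentations, the trial succeeds.

The trial also fails if all $J$ rounds end without success. A success gives a solution of cost at most $60\sigma j+4\sigma k=O(k\sigma\log n)$. Step 4 uses $k\le j$ augmenting searches, each within one component, so a trial takes $n^{1+o(1)}+\tilde O(jr)$ time.

*Fresh samples give success.* Call a sampled pair *fresh* if $\pi(e)\le3\sigma$ at its turn. Fresh pairs are accepted and pairwise disjoint.

Suppose at least $0.95j$ samples are fresh. Submodularity gives $F(A')\ge0.95j\cdot57\sigma$, so $|I|\ge1.8j$. Since $|A'|\le2j$, at least $0.75j$ fresh pairs lie inside $I$.

By Lemma 3.1, $p(v)\le3\sigma$ whenever it is doubled. Each vertex therefore lies on at most $L$ accepted paths. Lemma 3.4 gives $\Psi(2\sigma)\ge0.75j\sigma/(2L)$. Each augmentation contributes at most $4\sigma$, so the round succeeds.

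*Otherwise, many pairs die.* Let $\mu$ be the sampling distribution of the round. The round makes *progress* if the pairs with $\pi>3\sigma$ at its end have $\mu$-measure at least $1/100$.

In expectation, at most $j/100$ samples fail to be fresh while this measure is still below $1/100$. By Markov's inequality, each round succeeds or makes progress with probability at least $4/5$.

The sets $\mathcal L_i$ are nested. For a component $R$ containing live pairs, let
$$a_R=\sum_x(1+\log_2\deg x),$$
where $\deg x$ counts live partners and the sum is over vertices of $R$ that have one. Let $\Phi=\sum_R(1+\log_2a_R)$. Every summand in both sums lies between 1 and $O(\log n)$.

Removing a fraction $\varepsilon$ of the partners of $x$ lowers its summand by at least $\varepsilon$. The same holds for the summand of $R$ when $a_R$ loses a fraction $\varepsilon$. So progress multiplies $\Phi$ by at most $1-\Omega(1/\log^2n)$, and it can occur only $O(\log^3n)$ times. With high probability, a trial therefore succeeds or reaches an empty $\mathcal L_i$.

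*An empty set bounds $g$.* Let $e_1,\dots,e_g$ be the pairs of the given connections. If $\mathcal L_i$ is empty, each has $\pi>2\sigma$. By submodularity,
$$\sum_l\nu(e_l)\le60\sigma g-F\Bigl(\bigcup_le_l\Bigr)+F(A),$$
which is at most their total network length plus $30\sigma|A|$.

We have $|A|\le2jJ$, and the total charge is at most $\sigma+3\sigma jJ$. Lemma 3.1 now gives
$$2\sigma g\le\sigma g+\sigma+63\sigma jJ,$$
so $g=O(jJ)$. The preceding trial returned $k\ge j/(22L)$. Finally, if $g\ge1$, the trial $j=1$ succeeds, because a live pair exists and the first sample is fresh. ∎

*Proof of Proposition 4.1.* An extension attaining $\Psi(d+\delta)$ supplies at least $\Psi(d+\delta)/(2\delta)$ disjoint augmenting paths of net-cost at most $2d+2\delta$. By Lemma 4.2, at least half of them become connections with probability at least $3/5$.

Apply Lemma 4.3 with $\sigma=22\delta$, repeat the construction $O(\log n)$ times, and lift the largest solution. Its gap at time zero is its gap at time $\theta$ plus $2\theta k$. ∎

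## 5 Our Scaling Algorithm

It suffices to compute minimum-cost perfect matchings. Take two copies of $G$ and join each vertex to its copy at cost $2nC$. A cheapest perfect matching restricts to an optimal matching of $G$. Subgraphs of the doubled graph are separable, by applying a constant number of separator rounds to their projections.

Multiply all costs by $U=2n^3$. Call a blossom *small* if it has at most $8n^{2/3}$ vertices, and *large* otherwise. Sections 6 and 7 prove the following.

**Proposition 5.1.** *Let $\Gamma\ge n^3$. Suppose a subgraph of $G$ has a perfect matching $M^*$, and we are given an integral state on it with only small blossoms and $c(M^*)-\operatorname{val}\le\Gamma$. In $n^{4/3+o(1)}$ expected time we can compute costs $\tilde c$ and an integral state for them such that:*

- $\|\tilde c-c\|_1\le\Gamma/10$;
- *at most $n^{1/3}$ vertices are free;*
- *the values $z$ of the large blossoms sum to at most $\Gamma/4$.*

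*Proof of Theorem 1.1.* Start with the empty matching, $y=-UC$ and $\Gamma=2nUC$. After each scale, delete the free vertices, so that the current matching $M$ is perfect. We prepare the input for $\Gamma/2$ as follows.

Obtain $y'$ from $y$ in three steps:

1. Subtract $z_B$ on each large blossom $B$.
2. For each edge with $\tilde c>c$, subtract the difference at one endpoint.
3. Round down to even integers.

Put $\bar c(uv)=c(uv)-y'(u)-y'(v)$. Call the maximal small blossoms, without deleted vertices, *cells*. Edges between cells have $\bar c\ge0$. At most one edge of $M$ leaves each large blossom, so the edges of $M$ between cells have total $\bar c$ at most $\Gamma/10+\Gamma/4+n\le\Gamma/2$.

Apply (T4) to each cell with costs $\bar c$, and add $y'$ to the resulting duals. This takes $n^{4/3+o(1)}$ time. It gives a state for $c$ with only small blossoms and some matching $M'$. Within each cell, $M'$ is no more expensive than $M$ under $\bar c$. By (1),
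$$c(M)-\operatorname{val}=\bar c(M)-\bar c(M')\le\Gamma/2.$$

Stop after the first scale with $\Gamma\le U$. Reinsert all deleted vertices as free vertices with sufficiently low duals. Match the $O(n^{1/3}\log(nC))$ free vertices by Edmonds' searches.

The resulting perfect matching is cheapest for costs that differ from $c$ by at most $U/10+O(n^2)<U$ in $\ell_1$ norm. Matching costs under $c$ are multiples of $U$, so it is cheapest for $c$. ∎

## 6 Algorithm for Each Scale

Let $a$ be a sufficiently large constant, and set
$$q=\lceil\sqrt{\log n}\rceil,\qquad\beta=\kappa n^{1/q},\qquad\zeta=600\kappa^q,\qquad Q=\lceil a\zeta n^{1/6}\rceil.$$
Both $\beta$ and $\zeta$ are $n^{o(1)}$.

We run phases while the number $f$ of free vertices exceeds $n^{1/3}$. In each phase, let $D$ be the largest even integer at most $\Gamma/(aQf\log n)$, and put
$$r=n^{4/3}/f,\qquad\Lambda=\zeta D,\qquad T=2QD+2\Lambda.$$
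Note that $D\ge n$ and $T=O(QD)$. We call the state on $G$ the *real* state.

### 6.1 First step: building the model

Copy the real state and contract every blossom of depth greater than $D$. Multiply all slacks by $Q$, keep the remaining values $z$, and set $y=0$. These data determine new costs.

To each free vertex $v$, attach a path $vv'v''$. The edge $vv'$ is matched, and $v'v''$ has slack $\Lambda$. Call the result the *initial model*, with matching $M_0$ and net-costs $\phi_0$.

Compute a separator by (T1), and let $S$ be the set of model vertices containing a separator vertex. Then $|S|=O(n/\sqrt r)=O(n^{1/6}f)$. Charge every vertex of $S$ by $D+\Lambda$. The model is now shallow and has distance at least $2\Lambda$.

### 6.2 Second step: sweeping the windows

Put $\delta_i=\kappa^{q-i}D$. Searches in this step run on copies of the model. Start with $d=\Lambda$, and repeat the following *window* while $d<T$.

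1. For each level $i=1,\dots,q$, call FastMatch$(d,\delta_i)$ repeatedly. Let $k^*$ count the augmentations applied so far at this level. If a call returns $k\le k^*/\beta$, discard its output and end the level. Otherwise, apply its output.
2. If a search confirms that the distance is at least $2d+D$, increase $d$ by $D/2$.

To *apply* an extension $N$, first normalize it. Compute the prices of Lemma 3.3 for $N$ in the dual solution reached by the search at time $d$, and round them up. Then, in the stored model:

1. Switch to $N$.
2. Charge $\Lambda$ at each vertex of $S$ whose mate changed.
3. Toll the prices.

### 6.3 Third step: updating the real state

Let $g$ be the number of augmentations applied in the model. Lemma 7.2 below supplies a real extension and real prices.

- If $g\ge f/Q$, Switch to the extension. This is an *augmenting* phase.
- Otherwise, Charge the prices and run the search for time $D/2$. This is a *raising* phase.

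## 7 Analysis of Algorithm

### 7.1 Correctness

**Lemma 7.1.** *During the second step, the model stays shallow, its free vertices have $y=0$, and its distance is at least $2d$. Each window advances $d$ with high probability.*

*Proof.* Depths never increase. The only unmatched edges at $S$ that can lose their slack bound are those just removed from the matching, and the new charges restore it. Free vertices have degree one, so they lie in no nontrivial blossom and receive no prices. Their duals stay zero.

Suppose we apply $N$ with prices $p$. By (1) at time $d$ and Lemma 3.3, every augmenting path $P$ for $N$ satisfies
$$c(N\oplus P)-c(N)\ge2d-p(V(P))$$
under the old costs. Switch and Charge only lower costs of edges of $N$, and Toll adds at least $p(V(P))$. The distance therefore remains at least $2d$.

None of the cost changes lowers $c(N')-c(N)$ for any extension $N'$ of $N$. So applying an output of size $k$ at level $i$ lowers $\Psi(d+\delta_{i-1})$ by at least
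$$2\delta_{i-1}k-\kappa\delta_ik=\kappa\delta_ik.$$

When the level ends, Proposition 4.1 gives, with high probability,
$$\Psi_{\rm end}(d+\delta_i)\le\kappa\delta_ik^*/\beta\le\Psi_{\rm start}(d+\delta_{i-1})/\beta.$$
At the start of the window, $\Psi(d+\delta_0)\le n\delta_0$. After $q$ levels, therefore,
$$\Psi(d+D)\le n\delta_0/\beta^q=D.$$
Every augmenting path then has net-cost at least $2d+D$. ∎

**Lemma 7.2.** *After the second step we can compute, in $n^{1+o(1)}$ time:*

1. *an extension of the real matching with $g$ more edges and gap $O(gQD)$;*
2. *integral prices of total $O(gD+|S|\zeta D/Q+n)$ such that charging them makes the real distance at least $D$.*

*Proof.* Let $c_1$ be the model costs after the first step. Let $c_2$ and $M_1$ be the final costs and matching. For every matching $N$,
$$c_2(N)=c_1(N)-u(N)+\sum_B\iota_B\operatorname{ex}_B(N)+\text{const}.\tag{5}$$
Here $u\ge0$ collects the decreases on single edges, and $\iota_B$ is the total inflation of $B$. Each step of Toll lowers $z_B$ by the amount it inflates, so $\iota_B$ is at most the initial $z_B$.

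An applied extension of size $k$ has gap $O(kT)$. At most $2\operatorname{gap}(N)/\Lambda$ vertices of $S$ change mates. Lemmas 3.2 and 3.3 then give $\|u\|_1=O(gT)$.

*The extension.* Track the current cost of the current matching minus that of $M_0$. Augmentations and single-edge decreases add $O(gT)$ in total. Inflations add nothing, because both matchings have excess zero on the inflated blossom at that moment.

By (5), $c_1(M_1)-c_1(M_0)=O(gT)$. The charges of the first step only lowered edges of $M_0$, so $M_1$ has gap $O(gT)$ in the initial model. Remove the attached paths and expand the contracted blossoms by standard matchings. The real gap is no larger, which proves part 1.

*The prices.* Run the search on the final model until time $T$. Then $y\le T$ everywhere, with equality at the free vertices of $M_1$. Let $Y$ be the $2g$ vertices free in $M_0$ but not in $M_1$. By (1),
$$\operatorname{gap}(M_0)+\sum_{v\in Y}(T-y(v))=c_2(M_0)-c_2(M_1)+2gT.$$
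The right side is $O(gT)$, by (5) and $c_1(M_1)\ge c_1(M_0)$.

Take the prices of Lemma 3.3 for $M_0$, and add $T-y(v)$ at each $v\in Y$. Call the result $p_1$. Every augmenting path $P$ for $M_0$ satisfies
$$c_2(M_0\oplus P)-c_2(M_0)\ge2T-p_1(V(P)).$$

Let $p_2$ put each edge's total single-edge decrease, from both steps, on one endpoint. Since $\iota_B\le z_B$, the left side is at most $2\phi_0(P)+p_2(V(P))$. Thus $p=p_1+p_2$ has total $O(gT+|S|\Lambda)$ and satisfies
$$2\phi_0(P)+p(V(P))\ge2T.\tag{6}$$

Move prices on attached paths to the corresponding free vertices, and prices on contracted blossoms to their bases. Divide by $Q$ and round up. These are the real prices.

Suppose that, after charging them, some real augmenting path $P$ has net-cost at most $D$. Normalize $M\oplus P$, which only reroutes $P$ inside blossoms.

We claim that $M\oplus P$ has excess zero on every blossom $B$ that was contracted. Suppose not, and consider each blossom $B'\supseteq B$ of the old real state. The part of $z_{B'}$ removed by Charge has become slack on an edge of $P$ leaving $B'$. If $B'$ survives, then so does $B$, and normalization gives $B'$ positive excess. So the net-cost of $P$ is at least the old depth of $B$. That depth exceeds $D$, a contradiction.

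Hence $P$ projects to an augmenting path $\bar P$ of the initial model, and $P$ contains the base of each contracted blossom it meets. By Lemma 3.1,
$$\phi_0(\bar P)\le QD+2\Lambda,\qquad p(V(\bar P))\le QD.$$
Now (6) gives $2T\le3QD+4\Lambda$, contradicting the definition of $T$. ∎

### 7.2 Efficiency

At each level, every applied call after the first multiplies $k^*$ by at least $1+1/\beta$. A window therefore makes $O(q\beta\log n)=n^{o(1)}$ calls. The discarded outputs have total size at most $g$, and the expected number of windows is $O(T/D)=O(Q)$. So a phase takes $\tilde O(gr)$ time plus a term of expectation $n^{1+o(1)}Q$.

*Proof of Proposition 5.1.* Let $\mathcal G$ be the total increase of $\operatorname{val}$ in the real searches. Let $\mathcal E$ be the total absolute change of real costs plus the total decrease of $\operatorname{val}$. Since $\operatorname{val}\le\tilde c(M^*)$ at all times,
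$$\mathcal G\le\Gamma+\mathcal E.$$

A raising phase adds $fD/2$ to $\mathcal G$. By Lemma 7.2 and $|S|=O(n^{1/6}f)$, it adds $O(fD/a)$ to $\mathcal E$, including the rounding of odd slacks.

An augmenting phase adds $O(gQD)=O(\Gamma g/(af\log n))$ to $\mathcal E$. It lowers $f$ by $2g$, so the ratios $g/f$ of these phases sum to $O(\log n)$.

Thus $\mathcal E=O((\mathcal G+\Gamma)/a)$. For large $a$, this gives $\mathcal E\le\Gamma/10$ and $\mathcal G\le2\Gamma$.

The real searches run for total time at most $2\Gamma/n^{1/3}$. At any moment there are at most $n^{1/3}/8$ large maximal blossoms, and values $z$ rise only during these searches. The large blossoms therefore end with total $z$ at most $\Gamma/4$.

Each raising phase gains $\Omega(\Gamma/(Q\log n))$, and each augmenting phase removes at least a $1/Q$ fraction of the free vertices. So there are $O(Q\log n)$ phases. A raising phase has $g/f<1/Q$, so $\sum g/f=O(\log n)$ over all phases. The expected time is
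$$n^{1+o(1)}Q^2+\tilde O\Bigl(n^{4/3}\sum g/f\Bigr)=n^{4/3+o(1)}.\qquad∎$$

## 8 Conclusion

We have shown that weighted matching in minor-free graphs, bipartite or not, takes $n^{4/3+o(1)}\log(nC)$ expected time. Three questions remain open.

- Can the non-bipartite problem be solved in near-linear time?
- Can Proposition 4.1 be proved for deep blossoms? Flattening is responsible for one of the two factors $Q$. Removing it suggests the exponent $5/4$, which we have not proved.
- Can the exponent $3/2$ be improved for arbitrary real costs?

## References

1. E. Balkanski, A. Rubinstein, Y. Singer. An optimal approximation for submodular maximization under a matroid constraint in the adaptive complexity model. STOC 2019.
2. É. Bonnet, T. Korhonen, H. Le, J. Li, T. Masařík. Separator theorem for minor-free graphs in linear time. STOC 2026; arXiv:2512.01587.
3. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
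4. S. Dong, Y. Gao, G. Goranci, Y. T. Lee, R. Peng, S. Sachdeva, G. Ye. Nested dissection meets IPMs: planar min-cost flow in nearly-linear time. SODA 2022; arXiv:2205.01562.
5. R. Duan, S. Pettie, H.-H. Su. Scaling algorithms for weighted matching in general graphs. SODA 2017; arXiv:1411.1919.
6. J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. J. Res. Nat. Bur. Standards 69B, 1965.
7. H. N. Gabow. Data structures for weighted matching and extensions to $b$-matching and $f$-factors. arXiv:1611.07541.
8. H. N. Gabow, R. E. Tarjan. Faster scaling algorithms for general graph-matching problems. J. ACM 38, 1991.
9. N. Garg, J. Könemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. SIAM J. Comput. 37, 2007.

<!-- -->

11. N. Lahn, S. Raghvendra. A faster algorithm for minimum-cost bipartite matching in minor-free graphs. SODA 2019; arXiv:1807.04802.
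12. S. Lattanzi, B. Moseley, S. Suri, S. Vassilvitskii. Filtering: a method for solving graph problems in MapReduce. SPAA 2011.
13. G. Z. Li, J. Li, J. Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591.
14. R. J. Lipton, R. E. Tarjan. Applications of a planar separator theorem. SIAM J. Comput. 9, 1980.
15. OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, github.com/openai/math, 2026.
16. W.-K. Shih, S. Wu, Y. S. Kuo. Unifying maximum cut and minimum cut of a planar graph. IEEE Trans. Comput. 39, 1990.
17. J. W. Suurballe, R. E. Tarjan. A quick method for finding shortest pairs of disjoint paths. Networks 14, 1984.
18. A. Wice. Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496.
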